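\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem*{remark}{Remark}

\title{A Brill--Noether Theorem in Higher Rank, up to an Additive Constant}
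\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E$ be a semistable bundle of rank $r$ with $k>r$ independent sections on a general curve. We show that its Brill--Noether number is bounded below by a constant depending only on $k$. Up to the value of the constant, this is sharp for every ratio $k/r$.
\end{abstract}
\maketitle

\noindent Keywords: Brill--Noether theory, semistable bundles, general curves, Grassmannians

\noindent MSC: 14H60, 14H51, 14D15, 14M15

\section{Introduction}
Let $C$ be a general curve of genus $g$ over $\CC$. By the theorem of Griffiths and Harris \cite{GH}, a line bundle on $C$ of degree $d$ with $k$ independent sections satisfies $g-k(k-d+g-1)\geq 0$. A basic question of higher rank Brill--Noether theory is the following:
\begin{prob}
Given $k>r$, determine how small the degree of a semistable bundle of rank $r$ on $C$ with $k$ independent sections can be.
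\end{prob}
\noindent We prove that the lower bound predicted by counting parameters holds for all $r$ and $k$, with an error which is independent of the genus.

We set up notation in \S\ref{ss:not}, state the result and outline its proof in \S\ref{ss:main}, and compare it with earlier work in \S\ref{ss:earlier}. All curves are smooth, projective, connected, and of genus $g\geq2$.

\subsection{Brill--Noether Numbers}\label{ss:not}
The locus of stable bundles of rank $r$ and degree $d$ with at least $k$ sections has expected dimension
$$\rho(r,d,k)=r^2(g-1)+1-k\bigl(k-d+r(g-1)\bigr).$$
In terms of the slope $\mu=d/r$, this reads
\begin{equation}\label{eq:rho}
\rho(r,d,k)=kr\Bigl(\mu-\bigl(1-\tfrac rk\bigr)(g-1)\Bigr)-k^2+1 .
\end{equation}
The inequality $\rho\geq0$ fails for semistable bundles of higher rank. For instance, if a line bundle $L$ has Brill--Noether number $0$, then $L^{\oplus r}$ has Brill--Noether number $1-r^2$.

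\subsection{Main Result}\label{ss:main}
For a given number of sections, this failure is bounded.

\begin{thm}\label{thm:main}
For every $k$ there is a constant $c(k)$ with the following property. If $C$ is a general curve of any genus and $E$ is a semistable bundle on $C$ of rank $r<k$ and degree $d$ with $h^0(E)\geq k$, then
$$\rho(r,d,k)\geq -c(k).$$
Equivalently, $d\geq \frac{r(k-r)}{k}\,g-O_k(1)$.
\end{thm}

Every rational number greater than one is a ratio $k/r$ for which this bound is attained up to $O_k(1)$, see Proposition \ref{prop:sharp}. The proof has three steps.
\begin{enumerate}
\item A map $f\colon C\to X$ to a fixed smooth variety deforms along with a sufficiently general curve $C$. Hence $df$ induces zero on $H^1$. Together with an analytic estimate for $h^0$, this forces $df$ into the part of $f^*T_X$ of slope at least $g-o(g)$, see \S\ref{sec:def}.
\item We apply this to an auxiliary subbundle of $H^0(E)\otimes\CO_C$ and obtain the theorem with error $O_k(g/\log g)$, see \S\ref{sec:lead}.
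\item If the error were unbounded, the associated maps to a Grassmannian would be asymptotically extremal. We show that such a map factors through a rational homogeneous space $Y$ of Picard number one with $h^1(f^*T_Y)$ bounded. Riemann--Roch then gives a contradiction, see \S\ref{sec:const}.
\end{enumerate}

\subsection{Connections to Earlier Work}\label{ss:earlier}
There are many existence theorems for bundles with sections on a general curve, such as that of Teixidor i Bigas \cite{T}; see \cite{GT} for a survey. Much less is known about non-existence. The higher rank Clifford theorem \cite[Theorem 2.1]{BGN} gives a lower bound on $d$ which does not grow with $g$. Using curves on K3 surfaces, Feyzbakhsh and Li \cite{FL} obtain one of order $\sqrt{r(k-r)g}$. A lemma of Paranjape and Ramanan \cite{PR} passes from $E$ to $\det E$. The bounds derived from it by Lange and Newstead \cite{LN} are linear in $g$, and are sharp for $k=r+1$.

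Mercat's conjecture \cite{M} predicts $\mu\geq g/2-O(1)$ when $k\geq 2r$. Bakker and Farkas \cite{BF} proved it for general curves in rank two, which gives Theorem \ref{thm:main} for $(r,k)=(2,4)$. For $k>2r$, our coefficient $1-r/k$ is larger than the conjectured $1/2$. Thus for $(r,k)=(2,5)$ we obtain $d\geq 6g/5-O(1)$ in place of $d\geq g-O(1)$.

The use of the Kodaira--Spencer map in the first step goes back to Arbarello and Cornalba \cite{AC}. It was combined with Harder--Narasimhan filtrations in work on isomonodromy by Biswas, Heu and Hurtubise \cite{BHH} and by Landesman and Litt \cite{LL}. Our Lemma \ref{lem:rank} adapts the count of sections in \cite{LL}, with Proposition \ref{prop:h0} taking the place of Clifford's theorem.

\section{Deformation Theory on a Generic Curve}\label{sec:def}
In this section, we first bound the number of sections of a bundle in terms of its slopes. We then use this bound to restrict the differential of a map from the curve.

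Write $K$ and $T$ for the canonical and tangent bundles of $C$, and $\mu_{\max}$, $\mu_{\min}$ for the extreme Harder--Narasimhan slopes. In characteristic zero, both are additive under tensor products.

We call $C$ \emph{generic} if its moduli point lies on no proper closed subvariety of $M_g$ defined over $\Qb$. For fixed $r,d,k$, the curves carrying a semistable bundle of rank $r$ and degree $d$ with $h^0\geq k$ form a constructible subset of $M_g$ defined over $\Qb$. This subset is closed, by Langton's theorem \cite{La} and semicontinuity. Hence a generic curve carries such a bundle if and only if every curve does. For given $g$ and $k$, Theorem \ref{thm:main} excludes only finitely many pairs $(r,d)$ with $d\geq0$, so it suffices to prove it for generic curves.

\subsection{A Bound for Sections}
We use the following result of Liu and Petri \cite{LP}, see also \cite{KS}: there is $c_0>0$ such that in every sufficiently large genus $g$ there is a closed hyperbolic surface of systole at least $c_0\log g$. The argument below is a standard Bergman kernel estimate, in the spirit of \cite{DW}.

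\begin{prop}\label{prop:h0}
There is a positive function $\eta=\eta(g)=O(g/\log g)$ with the following property. If $\mu\geq g-1$ and $F$ is a bundle on a generic curve with $\mu_{\max}(F)\leq\mu$, then
$$h^0(F)\leq \rk F\cdot(\mu-g+1+\eta).$$
\end{prop}
\begin{proof}
Suppose first that $F$ is semistable of slope at most $g-1$. To bound $h^0(F)/\rk F$, we may replace $C$ by any curve of genus $g$ and then, by passing to Jordan--H\"older factors, assume that $F$ is stable. Let $R$ be the injectivity radius of the hyperbolic metric. For large $g$, we choose the curve so that $R\geq \frac{c_0}2\log g$.

By \cite{NS}, $F$ has a hermitian metric of constant central curvature. Fix $x\in C$ and uniformize $C$ by the unit disc, with $0$ mapping to $x$ and with metric $4|dw|^2/(1-|w|^2)^2$. In a suitable holomorphic frame, the metric on $F$ is $(1-|w|^2)^{a}$ times the standard one, where $a=\mu(F)/(g-1)\leq1$. The disc $|w|<t=\tanh(R/2)$ embeds in $C$. By the mean value inequality, any $\sigma\in H^0(F)$ satisfies
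$$\|\sigma\|_{L^2}^2\geq 4\pi|\sigma(x)|^2\int_0^{t^2}(1-u)^{a-2}\,du\geq 4\pi I\,|\sigma(x)|^2,$$
where $I=2\log\cosh(R/2)\geq R-2\log2$. For an orthonormal basis $\sigma_i$ of $H^0(F)$ we thus have $\sum_i|\sigma_i(x)|^2\leq \rk F/(4\pi I)$. Since $C$ has area $4\pi(g-1)$, integration gives $h^0(F)\leq \rk F\cdot(g-1)/I$.

In general, twist $F$ down by an effective divisor of degree $\lceil\mu-g+1\rceil$ and apply this bound to the Harder--Narasimhan factors. We may then take $\eta=1+(g-1)/I$.
\end{proof}

\subsection{Differentials of Maps}
For a homomorphism of bundles $\varphi\colon T\to N$, let $\nu(\varphi)$ denote the rank of the induced map $H^1(T)\to H^1(N)$.

\begin{lemma}\label{lem:ks}
Let $C$ be generic, let $X$ be a smooth variety defined over $\Qb$, and let $f\colon C\to X$ be a morphism. Then $\nu(df)=0$.
\end{lemma}
\begin{proof}
The curve and the map are defined over a finitely generated $\Qb$-subalgebra of $\CC$. Its spectrum $B$ carries a family of curves $\mathcal C\to B$ and a map $\mathcal C\to X$. Since $C$ is generic, $B$ dominates the moduli stack. After shrinking $B$, we may assume that it is smooth over that stack. The Kodaira--Spencer map is then surjective, so $H^1(T)\to H^1(T_{\mathcal C}|_C)$ is zero. But $df$ factors through $T_{\mathcal C}|_C$.
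\end{proof}

\begin{lemma}\label{lem:rank}
Let $C$ be generic, and let $N$ be a bundle of rank $n$ with $\mu_{\max}(N)\leq g-1-c$, where $c\geq0$. Then every non-zero $\varphi\colon T\to N$ satisfies
$$\nu(\varphi)\geq c-(n-1)\eta.$$
\end{lemma}
\begin{proof}
Put $F=K\otimes N^*$, and let $F'$ be the kernel of the map $F\to K^2$ dual to $\varphi$. It has rank $n-1$, and $\nu(\varphi)=h^0(F)-h^0(F')$ by Serre duality. Let the Harder--Narasimhan factors of $F$ have ranks $n_i$ and slopes $\mu_i\geq g-1+c$. The graded pieces of the induced filtration of $F'$ are subsheaves of these factors, of ranks $n_i'\leq n_i$ with $\sum n_i'=n-1$. Riemann--Roch and Proposition \ref{prop:h0} give
$$h^0(F)\geq\sum n_i(\mu_i-g+1),\qquad h^0(F')\leq\sum n_i'(\mu_i-g+1+\eta).$$
Subtracting proves the claim.
\end{proof}

\section{The Leading Term}\label{sec:lead}
In this section, we prove Theorem \ref{thm:main} with a weaker error term. We then show that its leading term cannot be improved.

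\subsection{Balanced Systems}\label{ss:bal}
A \emph{system} $(V,S)$ consists of a vector space $V$ of dimension $k$ and a subbundle $S\subset V\otimes\CO$. We write $Q$ for the quotient bundle. For a non-zero subspace $V'\subset V$, put
$$\theta(V')=\frac{\rk\bigl(S\cap(V'\otimes\CO)\bigr)}{\dim V'},\qquad \theta=\theta(V).$$
The system is \emph{balanced} if $\theta(V')\leq\theta$ for all such $V'$, and \emph{strictly balanced} if the inequality is strict for $V'\neq V$. Passing to annihilators shows that if $(V,S)$ is balanced, then so is $(V^*,Q^*)$, with $1-\theta$ in place of $\theta$.

Let $E$ be a bundle of rank $r$ with $h^0(E)\geq k>r$. Choose $V\subset H^0(E)$ of dimension $k$, and let $S$ be the kernel of evaluation. Among the subspaces $V'$ maximizing $\theta(V')$, choose one of smallest dimension. It defines a strictly balanced system whose quotient $Q'$ is a non-zero subsheaf of $E$. Thus
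\begin{equation}\label{eq:red}
\dim V'\leq k,\qquad 1-\tfrac rk\leq\theta(V')<1,\qquad \mu(Q')\leq\mu_{\max}(E).
\end{equation}

\begin{prop}\label{prop:bal}
Let $(V,S)$ be a balanced system on a generic curve with $0<\theta<1$. Put $g'=g-1-k^2\eta/4$. Then
$$\mu_{\max}(S)\leq-(1-\theta)g',\qquad \mu_{\min}(Q)\geq\theta g'.$$
\end{prop}
\begin{proof}
By duality it suffices to prove the first inequality, and we may assume $g'>0$. Let $A\subset S$ be the maximal destabilizing subbundle, of rank $s'$ and slope $-a$. Let $U\subset V\otimes\CO$ be the preimage of the Harder--Narasimhan step of $(V\otimes\CO)/A$ formed by the factors of slope greater than $g'-a$. Then
$$\mu_{\min}(U)\geq-a,\qquad \mu_{\max}\bigl((V\otimes\CO)/U\bigr)\leq g'-a.$$
The subbundle $U$ defines a map from $C$ to a Grassmannian, whose tangent bundle pulls back to $\Hom(U,(V\otimes\CO)/U)$. This bundle has rank at most $k^2/4$ and $\mu_{\max}\leq g'$. By Lemmas \ref{lem:ks} and \ref{lem:rank}, the differential of the map vanishes. Hence $U=V'\otimes\CO$ for a subspace $V'$, of dimension $k'$ say. It follows that
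$$0=\deg U\geq -as'+(k'-s')(g'-a),$$
that is, $a\geq(1-s'/k')g'$. Finally, $s'/k'\leq\theta(V')\leq\theta$.
\end{proof}

Combining this with \eqref{eq:red}, we obtain:

\begin{cor}\label{cor:lead}
If $E$ is a bundle of rank $r$ on a generic curve with $h^0(E)\geq k>r$, then
$$\mu_{\max}(E)\geq\bigl(1-\tfrac rk\bigr)\bigl(g-1-k^2\eta/4\bigr).$$
\end{cor}

\subsection{Sharpness}
The examples are exterior powers of dual span bundles.

\begin{prop}\label{prop:sharp}
Let $0<p<n$, and put $r=\binom{n-1}p$ and $k=\binom np$, so that $k/r=n/(n-p)$. A general curve of large genus carries a semistable bundle of rank $r$ with $h^0\geq k$ and degree $\frac{r(k-r)}k\,g+O_k(1)$.
\end{prop}
\begin{proof}
On a general curve, the least degree of a line bundle with $j+1$ sections is $d_j=g-\lfloor g/(j+1)\rfloor+j$. Let $L$ have degree $d_{n-1}$ and $n$ sections. It is globally generated. Let $Q$ be the cokernel of $L^{-1}\to H^0(L)^*\otimes\CO$. By \cite[Proposition 4.9]{LN}, $Q$ is semistable provided that $d_j/j\geq d_{n-1}/(n-1)$ for all $j<n-1$. This holds for large $g$.

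Thus $\Lambda^pQ$ is semistable of rank $r$ and slope $pg/n+O_k(1)$, and $p/n=1-r/k$. An element of the kernel of $\Lambda^pH^0(L)^*\to H^0(\Lambda^pQ)$ has zero wedge product with every fiber of $L^{-1}$. These fibers span $H^0(L)^*$ and $p<n$, so the kernel is zero.
\end{proof}

\section{Bounding the Error}\label{sec:const}
We now prove Theorem \ref{thm:main}. Suppose that it fails for some $k$. By \eqref{eq:rho} and \eqref{eq:red}, there is a sequence of generic curves $C$ with strictly balanced systems $(V,S)$ such that $\mu(Q)-\theta(g-1)\to-\infty$. We may assume that $\dim V$ and $\theta\in(0,1)$ are constant. Since $\mu(Q)\geq0$, we have $g\to\infty$.

Let $X$ be the Grassmannian of subspaces of $V$ of dimension $\rk S$, and let $f\colon C\to X$ be the map defined by $S$. The bundle $N=f^*T_X=\Hom(S,Q)$ has slope $\mu(Q)/\theta$, so
\begin{equation}\label{eq:neg}
\mu(N)-(g-1)\to-\infty .
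\end{equation}

\subsection{Pure and Mixed Bundles}
Fix a non-principal ultrafilter on the index set. From now on, a bundle means a sequence of bundles of bounded rank on our curves, and similarly for maps. Limits are taken along the ultrafilter, and assertions are meant for a set of indices belonging to it. In particular, ranks may be treated as constant. Since $\eta/g\to0$, Lemma \ref{lem:rank} gives the following:
\begin{equation}\label{eq:van}
\text{if }\varphi\colon T\to W,\quad \lim\frac{\mu_{\max}(W)}g<1,\quad \lim\frac{\nu(\varphi)}g=0,\quad\text{then }\varphi=0.
\end{equation}

We call $W$ \emph{pure of weight} $w\in\mathbb R$ if it is zero, or if $\mu_{\max}(W)/g$ and $\mu_{\min}(W)/g$ both tend to $w$. As the rank is bounded, it suffices that $\mu(W)/g$ and one of these two ratios tend to $w$. A \emph{mixed} bundle is a bundle with a finite increasing filtration by subbundles $W_{\leq w}$ such that each $\gr_wW$ is pure of weight $w$. Duals and tensor products of mixed bundles are mixed.

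Subbundles and filtrations are determined at the generic point of $C$. We always saturate images and sums, and give subbundles and quotients the induced filtrations. For a filtered bundle, put
$$D(W)=\lim\frac{\deg W}{g}-\sum_w w\,\rk\gr_wW .$$
If $U$ is a subbundle of a mixed bundle $W$, then $\gr_wU$ injects into $\gr_wW$. Hence $D(U)\leq0$, with equality exactly when $U$ is mixed. In that case we call $U$ \emph{tight}. The quotient $W/U$ is then mixed as well, since $D(W/U)=0$ and $\gr_wW\to\gr_w(W/U)$ is generically surjective.

The next lemma is the usual argument showing that semistable objects of a fixed slope form an abelian category.

\begin{lemma}\label{lem:strict}
Let $\varphi\colon W\to W'$ be a filtered map of mixed bundles. Then its kernel and image are tight. Moreover $\varphi$ is strict, that is, $\varphi(W)\cap W'_{\leq w}=\varphi(W_{\leq w})$ at the generic point for all $w$.
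\end{lemma}
\begin{proof}
Give $J=W/\ker\varphi$ the quotient filtration, and let $I\subset W'$ be the saturated image. The map $J\to I$ is filtered and generically bijective. Hence $D(J)\leq D(I)$, and equality forces the two filtrations to agree generically. Now
$$0=D(\ker\varphi)+D(J)\leq D(\ker\varphi)+D(I),$$
and both terms on the right are at most zero.
\end{proof}

It follows that sums, intersections and annihilators of tight subbundles are tight, and so are their images and preimages under filtered maps.

By Proposition \ref{prop:bal} and \eqref{eq:neg}, $S$ is pure of weight $\theta-1$ and $Q$ is pure of weight $\theta$. Thus $V\otimes\CO$ is mixed. For $V'\neq 0$ we have $D(V'\otimes\CO)=(\theta(V')-\theta)\dim V'$. Since the system is strictly balanced,
\begin{equation}\label{eq:simple}
V'\otimes\CO\text{ is tight only for }V'=0\text{ and }V'=V.
\end{equation}
The bundle $\fe=\End(V)\otimes\CO$ is mixed, with graded pieces
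$$\fn=\Hom(Q,S),\qquad \fl=\End S\oplus\End Q,\qquad N$$
of weights $-1$, $0$, $1$. Here $\fp=\fe_{\leq0}$ is the stabilizer of $S$. Composition, the bracket and the trace are filtered maps.

\subsection{A Constant Lie Algebra}
Let $\F\subset N$ be the smallest tight subbundle containing the image of $df$. It is non-zero, since $Q$ has positive weight and so $f$ is not constant. Our aim is to show that $\F$ is the image of a Lie subalgebra of $\End V$. The method is Cartan's prolongation.

Let $\fl_1\subset\fl$ be the kernel of the natural map $\fl\to R:=\Hom(\F,N/\F)$, and let $\fh\subset\fp$ be its preimage. Both are tight and closed under the bracket.

\begin{lemma}\label{lem:q}
There is a tight subbundle $\fq\subset\fe$ with $\fq\cap\fp=\fh$ whose image in $N$ is $\F$.
\end{lemma}
\begin{proof}
Let $X_1\to X$ be the Grassmann bundle of subspaces of $T_X$ of dimension $\rk\F$. Then $\F$ defines a lift $f_1\colon C\to X_1$. The bundle $W=f_1^*T_{X_1}$ sits in an exact sequence
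$$0\to R\to W\to N\to0,$$
so it is mixed with weights $0$ and $1$. Let $H\subset W$ be the Harder--Narasimhan step formed by the factors with $\lim\mu/g=1$. By Lemma \ref{lem:ks} and \eqref{eq:van}, the image of $df_1$ lies in $H$. Since $H$ is pure of weight $1$, strictness of $H\to W$ gives $H\cap R=0$. The image of $H$ in $N$ is tight and contains that of $df$, hence contains $\F$. Let $H'\subset H$ be the preimage of $\F$.

The action of $GL(V)$ on $X_1$ gives a map $\alpha\colon\fe\to W$. It lifts $\fe\to N$ and restricts to $\fp\to\fl\to R$, so it is filtered with kernel $\fh$. The quotient of $W$ by the image of $\alpha$ is pure of weight $0$, and $H'$ is pure of weight $1$. Hence $H'$ lies in the image of $\alpha$, and we may take $\fq=\alpha^{-1}(H')$.
\end{proof}

\begin{lemma}\label{lem:g}
There is a tight subbundle $\fg\subset\fe$, closed under the bracket, whose image in $N$ is $\F$. At the generic point, it contains the identity and an idempotent $z$ with kernel $S$.
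\end{lemma}
\begin{proof}
Since $\fh$ preserves $\F$, the bracket induces a map
$$b\colon\fh\to\Hom\bigl(\fq/\fh,\ (\fq+\fp)/\fq\bigr).$$
The target is pure of weight $-1$, so $b$ is filtered. Its kernel $\fh'$ is the normalizer of $\fq$ in $\fh$, and is a tight subalgebra. By strictness, $b(\fh)=b(\fn)$ at the generic point. Hence $\fh'\to\fl_1$ is generically surjective.

The element $z_0=(0_S,1_Q)$ of $\fl$ acts on $N$ as the identity, so it lies in $\fl_1$. Lift it to an element $z$ of the generic fiber of $\fh'$. Then $z$ is an idempotent with kernel $S$. The eigenspaces of $\ad z$ for $-1,0,1$ split the generic fiber of $\fe$ as $\fn\oplus\fl\oplus N$. Both $\fq$ and $\fh'$ are stable under $\ad z$, so generically
$$\fq=\fn\oplus\fl_1\oplus\F,\qquad \fh'=\fn'\oplus\fl_1,\qquad\text{where }\ \fn'=\{y\in\fn\mid[y,\F]\subset\fl_1\}.$$
Let $\fg$ be the subbundle with generic fiber $\fn'\oplus\fl_1\oplus\F$. It is closed under the bracket, since $\fh'$ is, and since $[\fl_1,\F]\subset\F$, $[\fn',\F]\subset\fl_1$ and $[\F,\F]=0$.

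It remains to see that $\fg$ is tight. Let $\fz\subset\fh'$ be the preimage of $\CO\cdot z_0$, and let $t\colon\fz\to\CO$ be the coefficient of $z_0$. Then $\fz$ is tight, and its generic fiber is spanned by $\fn'$ and $z$. Consider the filtered map
$$\fq\to\Hom(\fz,\fe/\fh'),\qquad x\mapsto\bigl(\zeta\mapsto[\zeta,x]-t(\zeta)x\bigr).$$
Write $x=x_{-1}+x_0+x_1$ in terms of eigenvectors. For $\zeta\in\fn'$ we always have $[\zeta,x]\in\fh'$. For $\zeta=z$ we get $-2x_{-1}-x_0$, which lies in $\fh'$ exactly when $x_{-1}\in\fn'$. Thus $\fg$ is the kernel of this map.
\end{proof}

\begin{lemma}\label{lem:flat}
The subbundle $\fg\subset\End(V)\otimes\CO$ is constant.
\end{lemma}
\begin{proof}
We must show that the second fundamental form $\beta\colon T\to M:=\Hom(\fg,\fe/\fg)$ vanishes. The bundle $M$ is mixed, with integer weights between $-2$ and $2$.

Locally write $S=\gamma S_0$, with $S_0$ constant and $\gamma$ taking values in $GL(V)$. For a local section $x$ of $\fe_{\leq w}$ we then have
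\begin{equation}\label{eq:trans}
dx\equiv[d\gamma\,\gamma^{-1},x]\mod \fe_{\leq w},
\end{equation}
and $d\gamma\,\gamma^{-1}$ represents $df$. In particular, differentiation raises weights by at most one.

Spread $S$ and $\fg$ out over a family $\mathcal C\to B$, as in the proof of Lemma \ref{lem:ks}. Formula \eqref{eq:trans} holds on $\mathcal C$ as well, and the generic point of $C$ lies over that of $\mathcal C$. Hence $\beta$ extends to a map $T_{\mathcal C}|_C\to M_{\leq1}$. It follows that $H^1(T)\to H^1(M_{\leq1})$ is zero.

Along $C$, the differential $df$ takes values in $\F$, and $\gr\fg$ is generically stable under $\ad\F$. By \eqref{eq:trans}, $\beta$ therefore factors through a map $\beta_0\colon T\to M_{\leq0}$. The long exact cohomology sequence gives $\nu(\beta_0)\leq h^0(\gr_1M)$. This is $o(g)$ by Proposition \ref{prop:h0}, since $\gr_1M$ is pure of weight $1$. Now \eqref{eq:van} shows that $\beta_0=0$.
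\end{proof}

\subsection{The Homogeneous Space}
We now regard $\fg$ as a Lie subalgebra of $\End V$. This turns our asymptotic information into an exact statement.

\begin{prop}\label{prop:homog}
The bundle $\F$ is a direct summand of $N$, and $\mu(\F)=\mu(N)$.
\end{prop}
\begin{proof}
We first show that $\fg$ acts irreducibly on $V$. The associative algebra $A$ generated by $\fg$ is a sum of images of boundedly many tensor powers of $\fg$, so it is tight. Its Jacobson radical is $J=A\cap A^\perp$, where $\perp$ refers to the trace form. Hence $J$ and $JV$ are tight. Since $JV\neq V$, \eqref{eq:simple} gives $J=0$.

Thus $V$ is a direct sum of simple $A$-modules $V_i$. At the generic point each is stable under $z$, so $S=\ker z$ is the direct sum of its intersections with them. Hence $\theta$ is a weighted average of the $\theta(V_i)$. As the system is strictly balanced, $V$ is simple.

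An irreducible linear Lie algebra is semisimple up to scalars. So $\fg=\CC\cdot\mathrm{id}\oplus\operatorname{Lie}G$ for a connected semisimple group $G\subset SL(V)$. For general $x\in C$, the element $z(x)\in\fg$ is an idempotent with kernel $S_x$. The Lie algebra of the stabilizer $P\subset G$ of $S_x$ is the sum of the non-positive eigenspaces of $\ad z(x)$. Hence $P$ is parabolic, and the orbit $Y=G\cdot S_x\subset X$ is closed, with tangent space $\F_x$.

Near $x$, we may lift $df$ to a $1$-form with values in $\operatorname{Lie}G$. Integrating it shows that a neighborhood of $x$ maps to $Y$. Therefore $f(C)\subset Y$ and $\F=f^*T_Y$. The decomposition $\End V=\fg\oplus\fg^\perp$ is stable under $G$ and under $\ad z(x)$. So the image of $\fg^\perp$ is a complement to $T_Y$ in $T_X|_Y$, which proves the first claim.

The representation $V$ is a tensor product of representations of the simple factors of $\operatorname{Lie}G$. Since $z(x)$ has only two eigenvalues on $V$, it has a non-zero component in only one simple factor. On that factor, $\ad z(x)$ has eigenvalues $-1,0,1$. Choose simple roots which are non-negative on $z(x)$. The highest root takes the value $1$, so exactly one simple root is non-zero on $z(x)$.

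Thus $P$ is a maximal parabolic subgroup, and its character group has rank one. The traceless part of $z(x)$ acts as the identity on the tangent spaces of both $X$ and $Y$ at $S_x$. Comparing determinants gives
$$\frac{c_1(T_Y)}{\dim Y}=\frac{c_1(T_X|_Y)}{\dim X},$$
which is the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:homog}, \eqref{eq:neg} and Riemann--Roch, we have $h^0(K\otimes\F^*)\to\infty$. Since $\F$ is a direct summand of $N$, Lemma \ref{lem:ks} shows that $H^1(T)\to H^1(\F)$ is zero. By Serre duality, every section of $K\otimes\F^*$ lies in the kernel $F'$ of the map $K\otimes\F^*\to K^2$ dual to $df$.

So $F'$ has bounded rank and $h^0(F')\to\infty$. Applying Corollary \ref{cor:lead} with $m$ sections gives $\lim\mu_{\max}(F')/g\geq1-\rk F'/m$ for every large $m$. On the other hand, $K\otimes\F^*$ is pure of weight $1$. Hence the maximal destabilizing subbundle $F''$ of $F'$ is pure of weight $1$.

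The kernel of $\F\to K\otimes(F'')^*$ is then tight by Lemma \ref{lem:strict}. It is a proper subbundle of $\F$ and contains the image of $df$. This contradicts the choice of $\F$.
\end{proof}

\begin{remark}
The argument of this section does not give a value for $c(k)$, so it does not determine the least degree exactly. The direct sums in \S\ref{ss:not} show that $c(k)$ must grow with $k$. Corollary \ref{cor:lead} is explicit in its dependence on $k$. It gives $\mu\geq(1-r/k-o(1))g$ even when the rank and the number of sections grow with the genus, provided that $k=o(\sqrt{\log g})$.
\end{remark}

\end{document}
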